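\documentclass[11pt,twoside]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\newtheorem{cor}[thma]{Corollary}
\newtheorem{defi}[thma]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ww}{\mathtt{w}}
\newcommand{\bb}{\mathtt{b}}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Slow Mixing for Dimer Models with a Gaseous Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dimer model with periodic edge weights can have gaseous regions, in which the height function is flat. We show that a gaseous region surrounded by the liquid region forces every local Markov chain for the model to take a time exponential in the diameter to mix, and even to find the limit shape. This holds for all periodic planar bipartite graphs, weights and boundary conditions. In particular, the Glauber dynamics is exponentially slow for every non-uniform two-periodic weighting of the Aztec diamond and for uniform diabolo tilings of the fortress. The proof estimates the inverse Kasteleyn matrix without using a formula for it.
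\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Terminology}
A \emph{dimer cover} of a graph is a set of edges meeting every vertex exactly once. In the \emph{dimer model}, a cover is chosen with probability proportional to the product of its edge weights. On a planar bipartite graph, a cover is encoded by a \emph{height function} on the faces. When the weights are periodic and the region has diameter of order $n$, the height function divided by $n$ converges to a \emph{limit shape} \cite{CKP,KOS,She}. The slope of the limit shape divides the region into \emph{frozen}, \emph{liquid} and \emph{gaseous} parts. The limit shape is curved in the liquid part and flat in the gaseous part.

The \emph{Glauber dynamics} picks a face uniformly at random and resamples the height there, given the other heights. Its \emph{mixing time} is the number of steps needed to come within total variation distance $1/4$ of equilibrium from the worst starting point.

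\subsection{Local dynamics for nice regions}
For uniform domino and lozenge tilings the mixing time is polynomial in $n$, by work of Luby, Randall and Sinclair \cite{LRS}, Randall and Tetali \cite{RT} and Wilson \cite{Wil}. Much finer results are available for particular boundary conditions; see \cite{CMT,LT15,LT23} and, for the hexagon, \cite{AT}. None of these models has a gaseous phase.

The standard example which does have one is the uniform measure on diabolo tilings of the \emph{fortress}, a piece of the square-octagon lattice. It is equivalent to a \emph{two-periodic} weighting of the Aztec diamond \cite{Pro}. Chhita and Young \cite{CY} computed the inverse Kasteleyn matrix for these weightings in order to make the gaseous region accessible. Its equilibrium behavior is now known in detail \cite{CJ,DK,BB,CDF}, including the fact that the height of a gaseous region has fluctuations of order one \cite{BN}.

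The dynamics is less well understood. On the fortress it is seen to be very slow in simulations, an observation going back to Propp. The closest rigorous work known to us is by Bhakta and Randall \cite{BR}. They used contour arguments to prove slow mixing for weighted versions of the fortress with sufficiently extreme weights, and left the uniform fortress open.

\subsection{Purpose}
The aim of this paper is to show that the gaseous region itself causes slow mixing, with no assumption on the weights. Call a gaseous region surrounded by the liquid region an \emph{island}. Theorem~\ref{thm:main} states that if the limit shape of any periodic planar bipartite dimer model has an island, then every local Markov chain preserving the dimer measure has mixing time at least $e^{cn}$. Moreover, the Glauber dynamics started from the highest cover stays a macroscopic distance from the limit shape for $e^{cn}$ steps.

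This settles the case of the uniform fortress. It also shows that the uniform weighting is the only two-periodic weighting of the Aztec diamond whose mixing time is less than exponential.

\subsection{Estimating inverse Kasteleyn matrices}
The mechanism is that the average height $X$ over a disc in the island is quantized. Except with probability $e^{-cn}$, it lies close to a fixed translate of $\Z$. A local chain changes $X$ slowly, so it cannot move the island up or down by one unit without passing through a very unlikely set.

Quantization follows once the inverse Kasteleyn matrix is known to be exponentially close, in the disc, to that of the infinite gaseous phase. We need this for general regions, and for weights which have been perturbed so as to raise the island. No formula is available here. Instead, we show that every inverse Kasteleyn matrix has entries at most $6$ after a suitable gauge transformation, and we identify this gauge in the liquid region with the solution of the dual variational problem. We then carry the resulting bound into the island.

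\subsection{Details}
Several ideas are borrowed. The linear algebra behind the constant $6$ is Rump's lower bound for the sign-real spectral radius \cite{Rum}, whose short proof we repeat. Lemma~\ref{lem:green} is a Combes--Thomas estimate \cite{CT}. The comparison of Fourier coefficients in Section~\ref{sec:quant} is modeled on Laughlin's flux insertion argument \cite{Lau}. The final step is the usual bottleneck bound \cite{LP}. The results which we use without proof are collected in Section~\ref{sec:notation}, apart from the description of the limit shapes of Aztec diamonds, which is needed only for Corollary~\ref{cor:aztec}.

\subsection{Remarks about the mixing time}
Our constant $c$ is not explicit. We expect the mixing time to be $e^{O(n)}$, but we do not prove a matching upper bound. We also do not prove fast mixing for models without a gaseous phase.

\subsection{Overview of the Paper}
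Section~\ref{sec:notation} contains the background and Section~\ref{sec:main} the statements. We estimate the inverse Kasteleyn matrix in the liquid region in Section~\ref{sec:liquid} and in the island in Section~\ref{sec:island}. In Section~\ref{sec:quant} we show that the height of the island is quantized and prove the theorem. Section~\ref{sec:aztec} treats Aztec diamonds and fortresses.

\section{Notation and Background Information}\label{sec:notation}

Let $G$ be a connected, simple, locally finite bipartite graph, drawn in the plane with piecewise smooth edges and bounded faces. The drawing, the coloring and the positive edge weights $\nu$ are $\Z^2$-periodic. We assume that every edge belongs to some $\Z^2$-periodic dimer cover. We identify each edge and each face with a periodically chosen point in it. An edge $e=(\ww,\bb)$ is oriented from its black vertex $\bb$ to its white vertex $\ww$, and we write $dg(e)=g(\ww)-g(\bb)$.

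A \emph{fractional cover} is a function $\omega\ge0$ on the edges which sums to $1$ at each vertex. Fix a periodic dimer cover $M_0$. The height function $h_\omega$ is defined, up to a constant, by
\[
\omega(e)-\one_{M_0}(e)=h_\omega(\text{face left of }e)-h_\omega(\text{face right of }e).
\]
For dimer covers we take it to be integer valued. The conditions $\omega\geq0$ are bounds on differences of heights, so maxima and minima of height functions are height functions. For a finitely supported function $\xi$ on the edges, let $\oint_f\xi$ be its signed sum anticlockwise around $f$. Then
\begin{equation}\label{eq:stokes}
\sum_e\xi(e)(\omega-\omega')(e)=\sum_f(h_\omega-h_{\omega'})(f)\oint_f\xi .
\end{equation}

The \emph{current} of a periodic fractional cover is $j=\sum_{e\in G/\Z^2}(\omega-\one_{M_0})(e)(\ww-\bb)$. Its height function is within bounded distance of the linear function $v$ with $\nabla^\perp v:=(\partial_2v,-\partial_1v)=j$. We use currents in place of slopes. They fill a polygon $N$, which we assume has nonempty interior. Every interior point of $N$ is the current of a strictly positive periodic fractional cover.

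Let $K(\ww,\bb)=\pm\nu(e)$ be a periodic Kasteleyn matrix for $G$. For a complex function $\alpha$ on the edges, put $K_\alpha(\ww,\bb)=K(\ww,\bb)e^{\alpha(e)}$. For a finite set of vertices $S$, let $Z(S)$ be the partition function of the graph it induces. Kasteleyn's theorem gives $Z(S)=|\det K|_S|$ if this graph has no holes. The same holds if $S$ is a union of dimers from a cover of $G$, or from a cover of a subgraph without holes.

On a finite graph without holes, with any positive weights, Kenyon's formula \cite{Ken} states that
\begin{equation}\label{eq:kenyon}
\mathbb{P}(e_1,\dots,e_m\in M)=\det\big(K(\ww_i,\bb_i)K^{-1}(\bb_i,\ww_k)\big)_{i,k=1}^m .
\end{equation}
Equivalently,
\begin{equation}\label{eq:mgf}
\E\exp\Big(\sum_{e\in M}\alpha(e)\Big)=\det\big(I+(K_\alpha-K)K^{-1}\big).
\end{equation}

\begin{thma}[Variational principle \cite{CKP,KOS,She,Kuc}; uniqueness \cite{DS}]\label{thm:vp}
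There is a continuous convex function $\sigma:N\to\R$ with the following property. Let $\Omega$ be a Jordan domain with piecewise smooth boundary. Suppose that the rescaled subgraphs $G_n/n$ approximate $\Omega$, have dimer covers, and have rescaled boundary heights converging uniformly. Let
\[
\mathcal{I}(u)=\int_\Omega\sigma(\nabla^\perp u)
\]
for Lipschitz functions $u$ with the limiting boundary values and $\nabla^\perp u\in N$ almost everywhere. Then $\mathcal I$ has a unique minimizer $H$, and $n^{-2}\log Z(G_n)\to-\mathcal{I}(H)$. The rescaled height function satisfies a large deviation principle in the uniform norm, with speed $n^2$ and rate $\mathcal I-\mathcal{I}(H)$.
\end{thma}

We also use the approximation result which goes with this theorem: a Lipschitz function on a square with current in $N$ is a uniform limit of rescaled height functions of dimer covers of $G$.

We next recall the description of the phases from \cite{KOS}. An interior point of $N$ is \emph{liquid} if $\sigma$ is smooth near it with positive definite Hessian. It is \emph{gaseous} if $\sigma$ is not differentiable there. For a gaseous current $j_0$, the subdifferential $\OO=\partial\sigma(j_0)$ is the closure of a hole in the amoeba of the spectral curve. It is compact and strictly convex, with nonempty interior. For $B$ in the interior of $\OO$, the operator $K(\ww,\bb)e^{B\cdot(\ww-\bb)}$ is invertible on $\ell^2$. Inserting it and its inverse in \eqref{eq:kenyon} gives the gaseous Gibbs measure $\mu$.

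Multiplying the weights by $e^{B\cdot(\ww-\bb)}$ does not change the dimer measure on a finite graph. So we fix $j_0$ and assume from now on that $0$ is in the interior of $\OO$. Set
\[
T(x)=\max_{B\in\OO}B\cdot x .
\]
Away from the origin, $T$ is positive, and it is $C^1$ because $\OO$ is strictly convex.

\begin{lemma}\label{lem:green}
For each $\delta\in(0,1)$ there are $\eps,C>0$ such that, if $\|\alpha\|_\infty\le\eps$, then $K_\alpha$ has an inverse $\GG_\alpha$ on $\ell^2$ with $\|\GG_\alpha\|\le C$ and
\[
|\GG_\alpha(\bb,\ww)|\le Ce^{-(1-\delta)T(\bb-\ww)}.
\]
\end{lemma}

\begin{proof}
For $B\in(1-\delta)\OO$, the inverse of $K(\ww,\bb)e^{B\cdot(\ww-\bb)}$ is $e^{B\cdot(\bb-\ww)}\GG_0(\bb,\ww)$, as one sees by moving the contours in its Fourier representation. These inverses have uniformly bounded norms. For small $\eps$, the Neumann series for $\GG_\alpha$ therefore converges uniformly after each of these conjugations. This gives $|\GG_\alpha(\bb,\ww)|e^{B\cdot(\bb-\ww)}\le C$, and we optimize over $B$.
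\end{proof}

For $\alpha$ real, small and finitely supported, let $\mu_\alpha$ be $\mu$ reweighted by $\exp(\sum_{e\in M}\alpha(e))$. Taking ratios in \eqref{eq:mgf} shows that \eqref{eq:kenyon} and \eqref{eq:mgf} hold for $\mu_\alpha$, with $K_\alpha$ and $\GG_\alpha$ in place of $K$ and $K^{-1}$.

\section{Slow mixing}\label{sec:main}

Let $G_n$ be induced subgraphs without holes, as in Theorem~\ref{thm:vp}. Let $\pi_n$ be the dimer measure on $G_n$ and let $H$ be the limit shape.

\begin{defi}
A nonempty compact connected set $\Gamma$ is an \emph{island} if there is a Jordan domain $V\supset\Gamma$, with $\overline V\subset\Omega$ and $V\setminus\Gamma$ connected, such that
\begin{itemize}
\item $H$ is $C^1$ near $\overline V$;
\item on $\Gamma$, the function $H$ and its gradient agree with those of an affine function with gaseous current $j_0$;
\item $\nabla^\perp H$ is liquid on $\overline V\setminus\Gamma$.
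\end{itemize}
\end{defi}

We call a Markov chain on the covers of $G_n$ \emph{$\kappa$-local} if it preserves $\pi_n$ and each step from $h$ to $h'$ satisfies $\sum_f|h(f)-h'(f)|\le\kappa n^2$. For the Glauber dynamics this sum is at most $1$. Reversibility is not required.

\begin{thma}\label{thm:main}
Suppose that $H$ has an island. Then there are $c,\kappa>0$ and, for all large $n$, a nonempty set $A_n$ of dimer covers, closed under raising the height function, such that
\begin{enumerate}
\item every cover in $A_n$ has $\sup_f|h(f)/n-H(f/n)|\ge c$;
\item every $\kappa$-local chain started from $\pi_n(\,\cdot\mid A_n)$ stays in $A_n$ for $e^{cn}$ steps with probability at least $1-e^{-cn}$.
\end{enumerate}
Every $\kappa$-local chain has mixing time at least $e^{cn}$ and, if it is reversible, spectral gap at most $e^{-cn}$. For the Glauber dynamics, (2) also holds from the highest cover.
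\end{thma}

\begin{cor}\label{cor:aztec}
The conclusions of Theorem~\ref{thm:main} hold for
\begin{enumerate}
\item the two-periodic Aztec diamond with any weights $a\neq b$;
\item uniform diabolo tilings of the fortress;
\item the Aztec diamond with the generic $k\times l$ periodic weights of \cite{BB}, for $k,l\ge2$.
\end{enumerate}
\end{cor}

There are three steps in the proof of the theorem:
\begin{itemize}
\item bounding the inverse Kasteleyn matrix on $V\setminus\Gamma$;
\item moving this bound into $\Gamma$, where it gives exponential closeness to the gaseous phase;
\item showing that the height of the island is quantized, even when the island is pushed upwards.
\end{itemize}
In the first two steps, $\alpha_n$ is any sequence of real functions on the edges of $G$ with $\|\alpha_n\|_\infty\to0$, and $K_n$ is the restriction of $K_{\alpha_n}$ to $G_n$. The dimer measure with these weights has density $e^{o(n^2)}$ with respect to $\pi_n$, so its limit shape is still $H$.

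\section{The inverse Kasteleyn matrix in the liquid region}\label{sec:liquid}

Write $j=\nabla^\perp H$. On $\overline V$, this takes values in a compact subset of the interior of $N$. The Euler--Lagrange equation for convex integrands \cite{ET} therefore gives a bounded field $z\in\partial\sigma(j)$ with $\int z\cdot\nabla^\perp v=0$ for all $v\in C_c^\infty(V)$. As $V$ is simply connected, $z=\nabla\varphi$ for a locally Lipschitz function $\varphi$, and so
\begin{equation}\label{eq:dual}
\nabla\varphi\in\partial\sigma(j)\quad\text{almost everywhere in }V .
\end{equation}
On $V\setminus\Gamma$, both $H$ and $\varphi$ are smooth by elliptic regularity, and $\nabla\varphi=\nabla\sigma(j)$.

\begin{prop}\label{prop:liquid}
Uniformly for $\bb/n$ and $\ww/n$ in compact subsets of $V\setminus\Gamma$,
\[
|K_n^{-1}(\bb,\ww)|\le\exp\big(n\varphi(\ww/n)-n\varphi(\bb/n)+o(n)\big).
\]
\end{prop}

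\subsection{A gauge with bounded inverse}

\begin{lemma}\label{lem:gauge}
There is a function $g$ on the vertices of $G_n$ such that the matrix $K^g(\ww,\bb)=K_n(\ww,\bb)e^{g(\ww)-g(\bb)}$ satisfies
\[
|K^g(\ww,\bb)|\le1\quad\text{and}\quad|(K^g)^{-1}(\bb,\ww)|\le6\qquad\text{for all }\ww,\bb .
\]
\end{lemma}

\begin{proof}
We use twice the fact that a system of inequalities $g(x)-g(y)\le\ell(x,y)$ has a solution if $\ell$ has nonnegative sum around every cycle.

Let $L(e,e')=K_n(\ww_e,\bb_e)K_n^{-1}(\bb_e,\ww_{e'})$. By this fact, it is enough to show that the largest geometric mean $\lambda$ of $|L|$ around a cycle is at most $6$. If $D$ is diagonal with entries $d_e\in(-1,1)$, then \eqref{eq:kenyon} gives
\begin{equation}\label{eq:positive}
\det(I-DL)=\E\prod_{e\in M}(1-d_e)>0 .
\end{equation}

We now follow \cite{Rum}. Conjugate $L$ by a positive diagonal matrix so that all entries have modulus at most $\lambda$. There is then equality along an optimal cycle $e_1,\dots,e_m$. Let $A$ be the corresponding principal submatrix. Choose $x_i=\pm3^{-i}$ in order, so that $A_{i,i+1}x_{i+1}$ has the sign of $\sum_{k\le i}A_{ik}x_k$. For $i<m$,
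\[
|(Ax)_i|\ge\lambda\Big(3^{-i-1}-\sum_{k>i+1}3^{-k}\Big)\ge\frac\lambda6|x_i| .
\]
Since $|A_{m1}|=\lambda$, we also have $|(Ax)_m|\ge\lambda(\frac13-\frac16)\geq\frac\lambda6|x_m|$. So $DAx=x$ for a diagonal matrix $D$ with entries of modulus at most $6/\lambda$. By \eqref{eq:positive}, $\lambda\le6$.
\end{proof}

\subsection{The limit of the gauge}

\begin{lemma}\label{lem:limit}
After adding a constant to $g$ for each $n$, we have $g(x)/n-\varphi(x/n)\to0$, uniformly for $x/n$ in compact subsets of $V\setminus\Gamma$.
\end{lemma}

\begin{proof}
Let $p(e)$ be the probability of the edge $e$ and let $s(e)=-\log|K^g(e)|$. By Lemma~\ref{lem:gauge} and \eqref{eq:kenyon},
\begin{equation}\label{eq:s}
s(e)\ge0,\qquad p(e)\le6e^{-s(e)},\qquad s(e)=-dg(e)+O(1).
\end{equation}

\emph{Step 1: bounded variation.} Fix $x\in V\setminus\Gamma$. Let $q_0$ be a strictly positive periodic fractional cover with current $j(x)$. Normalize its height function $h_0$ so that $h_0/n$ converges to the tangent plane of $H$ at $x$. There is $\gamma>0$ such that, for $\psi(y)=\gamma(|y-nx|-\varrho n/2)_+$ and any $\varrho>0$, both $h_0+\psi$ and $h_0-\psi$ are height functions of fractional covers.

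If $\varrho$ is small and $n$ is large, the mean height function $h_p$ is within $\gamma\varrho n/4$ of $h_0$ on the disc of radius $\varrho n$ about $nx$. On this disc, replace $h_p$ by the median of $h_0-\psi$, $h_p$ and $h_0+\psi$. This changes nothing near the boundary of the disc. We obtain a fractional cover $q$ of $G_n$ which equals $q_0$ on the disc of radius $\varrho n/2-O(1)$.

Since $p$ and $q$ have the same sums at the vertices, $\sum_e(q-p)(e)dg(e)=0$. By \eqref{eq:s}, $p(e)s(e)$ is bounded, and hence $\sum_eq(e)s(e)=O(n^2)$. It follows that
\begin{equation}\label{eq:bv}
\sum_{e/n\in F}|dg(e)|=O(n^2)\quad\text{for every compact }F\subset V\setminus\Gamma .
\end{equation}
As $V\setminus\Gamma$ is connected, after adding constants every subsequence of the rescaled functions $g/n$ has a further subsequence converging in $L^1_{\mathrm{loc}}$ to some $\tilde\varphi$.

\emph{Step 2: identifying the limit.} Fix a small square $Q\subset V\setminus\Gamma$ and a linear function $v$ with small current $k=\nabla^\perp v$. Let $D$ range over the lattice translates of $nQ$ by at most a small multiple of $n$. For a cover $M$, let $S(M,D)$ be the set of endpoints of its dimers which lie in $D$.

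For each $D$ there are only $e^{O(n)}$ possible sets $S(M,D)$. A union bound therefore gives covers $M$ of $G_n$, with rescaled heights converging to $H$, for which every $S=S(M,D)$ has probability at least $e^{-Cn}$. Writing $Z^g$ for partition functions with the weights $|K^g|$, this implies
\[
Z^g(S)Z^g(G_n\setminus S)\ge e^{-Cn}Z^g(G_n).
\]

Choose also covers $M'$ of $G$ whose rescaled heights converge to $H+v$ near $Q$. Let $S'=S(M',D')$, where $D'$ is $D$ shrunk by a constant, so that $S'\subset S$ and no edge joins $S'$ to $G_n\setminus S$. The set $U=S\setminus S'$ has $O(n)$ vertices, equally many of each color. Jacobi's identity for complementary minors and Lemma~\ref{lem:gauge} give
\[
Z^g(S')Z^g(G_n\setminus S)=Z^g(G_n)\,\big|\det(K^g)^{-1}|_U\big|\le Z^g(G_n)e^{O(n\log n)} .
\]
Thus $Z^g(S')\le e^{o(n^2)}Z^g(S)$.

We remove the gauge and apply Theorem~\ref{thm:vp} to $S$ and $S'$. Since $H$ minimizes the energy on the square, we obtain
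\[
\sum_{e\subset D}(\one_{M'}-\one_M)(e)\,dg(e)\le n^2\int_{D/n}\big(\sigma(j+k)-\sigma(j)\big)+o(n^2)+\sum_{e\text{ near }\partial D}|dg(e)| .
\]
The error is uniform in $D$ by compactness, and the last sum is over a strip of bounded width. Now average over the translates with a smooth probability density, and let $\eta$ be its convolution with $\one_Q$. By \eqref{eq:bv}, the last sum averages to $O(n)$, and the left side becomes
\begin{equation}\label{eq:pairing}
\sum_e\eta(e/n)(\one_{M'}-\one_M)(e)\,dg(e)+O(n).
\end{equation}

Apply \eqref{eq:stokes} with $\xi=\eta\,dg$. Since $\oint_fdg=0$, we have $|\oint_f\xi|\le Cn^{-1}\sum_{e\in\partial f}|dg(e)|$. So we may replace $h_{M'}-h_M$ by $v$, at a cost of $o(n^2)$. This replaces $\one_{M'}-\one_M$ by a periodic flow $J$ with zero divergence and $\sum_{e\in G/\Z^2}J(e)(\ww-\bb)=k$.

Next, collect the coefficient of $g$ at each vertex. These coefficients are $O(1/n)$, and their sum over a fundamental domain is $-n^{-1}k\cdot\nabla\eta+O(n^{-2})$. By \eqref{eq:bv}, treating $g$ as constant on each fundamental domain costs $O(n)$. Hence \eqref{eq:pairing} is $-n^2\int\tilde\varphi\,k\cdot\nabla\eta+o(n^2)$, and
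\[
-\int\tilde\varphi\,k\cdot\nabla\eta\le\int\eta\,\big(\sigma(j+k)-\sigma(j)\big)=-\int\varphi\,k\cdot\nabla\eta+O(|k|^2).
\]
As $k$ is an arbitrary small vector, $\int(\tilde\varphi-\varphi)\nabla\eta=0$. Shrinking $Q$ to a point shows that $\tilde\varphi-\varphi$ is constant.

\emph{Step 3: uniform convergence.} Fix a periodic fractional cover $q_0\ge\gamma>0$. Call a step along an edge $e$ \emph{good} if it goes from white to black, or if $p(e)\ge\gamma/2$. By \eqref{eq:s}, $g$ decreases by at most a constant along a good step. For a set $A$ of vertices in the interior of $G_n$,
\[
\sum_{\bb\in A,\ \ww\notin A}(q_0-p)(e)=\sum_{\ww\in A,\ \bb\notin A}(q_0-p)(e).
\]
Each step out of $A$ which is not good contributes at least $\gamma/2$ to the left side. Every other term comes from a good step and has modulus at most $1$. So a fixed fraction of the steps out of $A$ are good, and by isoperimetry there are at least $c|A|^{1/2}$ of these.

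It follows that at least $cm^2$ vertices can be reached from a vertex $x$ in at most $m$ good steps. At all of them, $g\ge g(x)-Cm$. Exchanging the colors gives $cm^2$ vertices, within $m$ steps of $x$, at which $g\le g(x)+Cm$. Take $m=\delta n$ with $\delta$ small. Since $\varphi$ is continuous, convergence in $L^1_{\mathrm{loc}}$ then implies locally uniform convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liquid}]
Lemma~\ref{lem:gauge} gives $|K_n^{-1}(\bb,\ww)|\le6e^{g(\ww)-g(\bb)}$. Now apply Lemma~\ref{lem:limit}.
\end{proof}

\section{The inverse Kasteleyn matrix in the island}\label{sec:island}

\begin{prop}\label{prop:island}
There are $x_0\in\Gamma$ and $r,c_1>0$, not depending on the sequence $\alpha_n$, such that the disc of radius $2r$ about $x_0$ lies in $\Gamma$ and, for all large $n$,
\[
|K_n^{-1}(\bb,\ww)-\GG_{\alpha_n}(\bb,\ww)|\le e^{-c_1n}\qquad\text{if }|\bb-nx_0|,\,|\ww-nx_0|\le2rn .
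\]
\end{prop}

The difference in the proposition must grow at rate $T$ along some path to the boundary of the island, while Proposition~\ref{prop:liquid} limits its size there in terms of $\varphi$. We first find a point $x_0$ at which the first effect wins.

\subsection{Choosing the point}
For an oriented rectifiable path $P$, write $\ell(P)=\int_PT(dx)$, and let $\Delta\varphi(P)$ be the value of $\varphi$ at the end of $P$ minus its value at the start. Let $W_s$ be the open $s$-neighborhood of $\Gamma$.

\begin{lemma}\label{lem:slack}
There are an interior point $x_0$ of $\Gamma$ and $s,c_0>0$, with $\overline W_{2s}\subset V$, such that every path $P$ in $\overline W_s$ which passes through $x_0$ and has both ends on $\partial W_s$ satisfies
\[
\max(\Delta\varphi(P),0)\le\ell(P)-c_0 .
\]
\end{lemma}

\begin{proof}
Call a path \emph{steep} if all of its subpaths satisfy $\Delta\varphi\ge\ell$. Fix $W=W_{s_0}$ with $\overline W\subset V$. Steep paths in $\overline W$ have bounded length, and their limits are steep.

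By \eqref{eq:dual} and the continuity of $j$, the distance from $\nabla\varphi(x)$ to $\OO$ tends to $0$ as $x$ approaches $\Gamma$. Hence $\Delta\varphi\le\ell$ for all paths in $\Gamma$, and a path in $\Gamma$ with $\Delta\varphi\geq\ell$ is steep.

We claim that some $x_0\in\Gamma$ lies on no steep path in $\Gamma$ with both ends on $\partial\Gamma$. Such a point is interior, since constant paths are steep. The lemma follows from the claim. Indeed, $\ell(P)$ is bounded below for the paths in the statement, and if $\Delta\varphi(P)\le\ell(P)-c_0$ failed along a sequence with $s,c_0\to0$, a limit of the offending paths would contradict the claim.

Suppose that the claim is false. We first show that every point of $W$ is the start of a steep path ending on $\partial W$, and the end of a steep path starting on $\partial W$. On $V\setminus\Gamma$, convexity gives
\begin{equation}\label{eq:steep}
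\nabla\varphi\cdot(j-j_0)\ge\sigma(j)-\sigma(j_0)\ge T(j-j_0)>0 .
\end{equation}
So the flow lines of $j-j_0$ are steep. They are the level lines of $\tilde H$, which is $H$ minus the affine function it equals on $\Gamma$. A flow line on which $\tilde H\ne0$ stays away from $\Gamma$, so by \eqref{eq:steep} it leaves $W$ in both directions. Points with $\tilde H\neq0$ are dense in $W\setminus\Gamma$. Taking limits gives the required paths for all points outside the interior of $\Gamma$. From an interior point, we follow a steep path to $\partial\Gamma$ and continue from there.

Next, we find a zero of the smoothed gradient of $\varphi$. Choose a regular value $\delta>0$ of $|j-j_0|$ smaller than its minimum on $\partial W$. Let $U$ be the component of $\{|j-j_0|<\delta\}$ containing $\Gamma$. On $\partial U$ the Hessian of $H$ is nonzero. As $H$ solves an elliptic equation there, $\det Dj=\det D^2H<0$. Since $|j-j_0|$ increases outwards, the argument of $j-j_0$ turns strictly, and in the same sense, along every component of the oriented boundary $\partial U$. Thus $j-j_0$ has nonzero degree on $\partial U$, and by \eqref{eq:steep} so does $\nabla\varphi$.

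For small $\varrho$, the mollification of $\nabla\varphi$ at scale $\varrho$ therefore vanishes at some $x_\varrho\in U$. By \eqref{eq:steep} again, $\dist(x_\varrho,\Gamma)\to0$ as $\varrho\to0$. Along a subsequence,
\[
\varrho^{-1}\big(\varphi(x_\varrho+\varrho x)-\varphi(x_\varrho)\big)\to\psi(x)
\]
locally uniformly. The limit satisfies $\psi(x)-\psi(y)\le T(x-y)$, and its mollified gradient vanishes at the origin.

The steep paths from and to $x_\varrho$ give, for every $R$, points $y_\pm$ with $|y_\pm|=R$ such that $\psi(y_+)\ge T(y_+)$ and $-\psi(y_-)\ge T(-y_-)$. Hence
\[
T(y_+)-T(y_+-x)\le\psi(x)\le T(x-y_-)-T(-y_-).
\]
Let $R\to\infty$ along a subsequence. Since $T$ is $C^1$ away from $0$, we get $B_+\cdot x\le\psi(x)\le B_-\cdot x$ for all $x$, where $B_\pm\in\partial\OO$. So $\psi$ is linear with gradient $B_+\ne0$, which is a contradiction.
\end{proof}

\subsection{Moving the vertices to the boundary of the island}

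\begin{proof}[Proof of Proposition~\ref{prop:island}]
Let $\EE=K_n^{-1}-\GG_{\alpha_n}$. In $nW_{2s}$ it satisfies both $K_{\alpha_n}\EE=0$ and $\EE K_{\alpha_n}=0$. Fix a small $\delta>0$. Below, constants multiplying $\delta$ do not depend on $\delta$.

Take $\bb\in nW_s$ and put $u=\EE(\cdot,\ww)$. Let $\chi$ be the indicator of the disc of radius $\delta n$ about $\bb$. Then $\chi u=\GG_{\alpha_n}K_{\alpha_n}(\chi u)$, and $K_{\alpha_n}(\chi u)$ is supported on $O(n)$ vertices next to the boundary of the disc. By Lemma~\ref{lem:green}, for large $n$ there is a vertex $\bb_1$ at distance $\delta n+O(1)$ from $\bb$ with
\[
|\EE(\bb_1,\ww)|\ge e^{(1-2\delta)T(\bb-\bb_1)}|\EE(\bb,\ww)| .
\]
In the same way, a white vertex $\ww\in nW_s$ can be moved to a vertex $\ww_1$, gaining a factor $e^{(1-2\delta)T(\ww_1-\ww)}$.

Choose $r\le\delta$ so that the disc of radius $2r$ about $x_0$ lies in $\Gamma$. Suppose that $|\EE(\bb,\ww)|>e^{-\delta n}$ for some $\bb,\ww$ within $2rn$ of $nx_0$. Move the black vertex until it leaves $nW_s$, and then do the same for the white vertex. Both procedures terminate because $|\EE|$ strictly increases. We reach vertices $\bb',\ww'$ with
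\[
|\EE(\bb',\ww')|\ge\exp\big(n((1-2\delta)L-\delta)\big),
\]
where $nL$ is the sum of the values of $T$ over all the moves.

The moves form a path from $\bb'$ to $\bb$ and a path from $\ww$ to $\ww'$. Rescale them, join them through $x_0$, and cut the two ends at $\partial W_s$. Lemma~\ref{lem:slack} applies to the resulting path and gives
\[
m:=\max\big(\varphi(\ww'/n)-\varphi(\bb'/n),0\big)\le L-c_0+C\delta .
\]
On the other hand, $\bb'/n$ and $\ww'/n$ lie in a compact subset of $V\setminus\Gamma$. Proposition~\ref{prop:liquid} and Lemma~\ref{lem:green} give $|\EE(\bb',\ww')|\le e^{nm+o(n)}$. Thus
\[
(1-2\delta)L-\delta\le m+o(1).
\]
Since $m$ is bounded, so is $L$. The last two displays then give $c_0\le C'\delta+o(1)$, which is false if $\delta$ is small and $n$ is large. So the proposition holds with $c_1=\delta$.
\end{proof}

\section{The height of the island}\label{sec:quant}

Let $y_n$ be the marked point of a face $f_0$ within bounded distance of $nx_0$, always chosen from the same $\Z^2$-orbit. Let $\theta$ be the polar angle about $y_n$. Fix a smooth nondecreasing function $\chi$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$, and set
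\[
\xi_R(e)=\frac1{2\pi}\int_e\chi\Big(\frac{|x-y_n|}R\Big)d\theta,\qquad X_R=\sum_fh(f)\oint_f\xi_R .
\]
We have $\|\xi_R\|_\infty=O(1/R)$. The coefficients $\oint_f\xi_R$ are nonnegative, are $O(R^{-2})$ and sum to $1$. So $X_R$ is a smooth average of the height over the disc of radius $R$.

Put $X=X_{rn}$, and let $\pi_{n,t}$ be $\pi_n$ reweighted by $e^{tX}$. By \eqref{eq:stokes}, this is the dimer measure with weights $\nu e^{t\xi_{rn}}$.

\begin{prop}\label{prop:quant}
There are $c_2>0$ and numbers $\vartheta_n$ such that, for every sequence $t_n=o(n)$ and all large $n$,
\[
\pi_{n,t_n}\big(\dist(X-\vartheta_n,\Z)\ge\tfrac38\big)\le e^{-c_2n}.
\]
\end{prop}

\subsection{The gaseous measure}
Under $\mu$ the heights are defined up to a common integer. So $X_R$ is defined modulo $1$, and $X_R-X_{R'}$ is a well defined real number.

\begin{lemma}\label{lem:gas}
There are $c_3>0$, numbers $\vartheta_n$, and radii $R_n$ so large that $\xi_{R_n}$ vanishes on $G_n$, with the following property. If $t_n=o(n)$ and $\alpha_n=t_n(\xi_{rn}-\xi_{R_n})$, then for all large $n$,
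\[
\mu_{\alpha_n}\big(\dist(X-\vartheta_n,\Z)\ge\tfrac18\big)\le e^{-c_3n}.
\]
\end{lemma}

\begin{proof}
By translation invariance we may keep $y_n$ fixed, and we measure distances from it. Let $A$ be a smooth compactly supported vector field with
\[
|A(x)|\le C(R+|x|)^{-1},\qquad|\nabla A(x)|\le C(R+|x|)^{-2},
\]
and let $\xi(e)=\int_eA\cdot dx$. We claim that for all real, small, finitely supported $\alpha$,
\begin{equation}\label{eq:var}
\Var_{\mu_\alpha}\Big(\sum_{e\in M}\xi(e)\Big)\le C'/R .
\end{equation}
By Lemma~\ref{lem:green}, the covariance of $\one_M(e)$ and $\one_M(e')$ decays exponentially in $|e-e'|$. It sums to zero over the edges $e'$ at any one vertex. Hence it sums to zero against $dF(e')$ for every linear function $F$. Taking $F(x)=A(e)\cdot x$ gives
\[
\Big|\sum_{e'}\Cov\big(\one_M(e),\one_M(e')\big)\xi(e')\Big|\le C(R+|e|)^{-2}.
\]
Multiplying by $|\xi(e)|$ and summing over $e$ proves \eqref{eq:var}.

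In particular, $\Var_\mu(X_R-X_{R'})\le C/R$ for $R'\ge R$. So the centered variables $X_R-h(f_0)-\E_\mu[X_R-h(f_0)]$ converge in $L^2$ to a limit $U$. Shifting the center of $X_R$ by a fixed vector of $\Z^2$ changes its density by the curl of a field of the above type, so the change in $X_R$ has variance $O(1/R)$. Therefore a translation changes $U$ by an integer plus a deterministic constant, and $e^{2\pi\ii U}$ is an eigenfunction of the translations. The measure $\mu$ is mixing, because its kernel decays, so this eigenfunction is constant. We conclude that, as $R\to\infty$, the variable $X_R$ modulo $1$ is within $o(1)$ of a deterministic number with probability tending to $1$.

Choose $R_n$ so large that $\xi_{R_n}$ vanishes on $G_n$ and that $X_{R_n}$ modulo $1$ is within $1/16$ of a deterministic number, except with probability $e^{-n}$. Let $Y=X-X_{R_n}-\E_\mu[X-X_{R_n}]$. The second derivative of $\log\E_\mu e^{tY}$ is a variance of the form \eqref{eq:var}. So for some $\lambda>0$,
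\[
\log\E_\mu e^{tY}\le Ct^2/n\qquad\text{for }|t|\le\lambda n .
\]
Chernoff's bound gives $\mu(|Y|\ge1/16)\le e^{-cn}$. This proves the lemma for $\mu$ itself, with a suitable $\vartheta_n$. Finally, $\mu_{\alpha_n}$ has density $e^{t_nY}/\E_\mu e^{t_nY}$, whose $L^2(\mu)$ norm is $e^{o(n)}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Comparing Fourier coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:quant}]
Take $\alpha_n$ from Lemma~\ref{lem:gas}. Then $\|\alpha_n\|_\infty\to0$, and $K_n$ is the Kasteleyn matrix of $\pi_{n,t_n}$. Let $\xi_0(e)=\frac1{2\pi}\int_ed\theta$ and $\beta=\xi_{rn}-\xi_0$. The function $\beta$ is supported within $rn+O(1)$ of $y_n$. By \eqref{eq:stokes},
\[
X-h(f_0)=\sum_e\beta(e)(\one_M-\one_{M_0})(e).
\]
Since $h(f_0)$ is an integer, \eqref{eq:mgf} gives, for each $k\in\Z$,
\[
\E_{\pi_{n,t_n}}e^{2\pi\ii kX}=\gamma_k\det(I+DK_n^{-1}),\qquad
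\E_{\mu_{\alpha_n}}e^{2\pi\ii kX}=\gamma_k\det(I+D\GG_{\alpha_n}).
\]
Here $D=K_{\alpha_n+2\pi\ii k\beta}-K_{\alpha_n}$ and $|\gamma_k|=1$. The determinants may be taken over the white vertices within $2rn$ of $nx_0$.

We have $e^{2\pi\ii k\xi_0(e)}=e^{\ii k\theta(\ww)}e^{-\ii k\theta(\bb)}$. So $K_{\alpha_n}+D$ is obtained from $K_{\alpha_n+2\pi\ii k\xi_{rn}}$ by multiplying on both sides by diagonal unitary matrices. If $|k|\le m:=\lfloor\eps n\rfloor$ with $\eps$ small, Lemma~\ref{lem:green} shows that it has a bounded inverse. Hence $(I+D\GG_{\alpha_n})^{-1}=K_{\alpha_n}(K_{\alpha_n}+D)^{-1}$ is bounded, and it preserves the functions supported in our disc. With $\EE=K_n^{-1}-\GG_{\alpha_n}$, Proposition~\ref{prop:island} now gives
\[
\frac{\det(I+DK_n^{-1})}{\det(I+D\GG_{\alpha_n})}=\det\big(I+(I+D\GG_{\alpha_n})^{-1}D\EE\big)=1+O(e^{-c_1n/2}).
\]
So the two Fourier coefficients differ by $O(e^{-c_1n/2})$, uniformly for $|k|\le m$.

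The function $F(x)=\sin^{2m}(\pi(x-\vartheta_n))$ is a trigonometric polynomial of degree $m$, and the moduli of its coefficients sum to $1$. By Lemma~\ref{lem:gas},
\[
\E_{\pi_{n,t_n}}F(X)\le\sin^{2m}(\pi/8)+e^{-c_3n}+O(e^{-c_1n/2}).
\]
On the event in the proposition, $F(X)\ge\sin^{2m}(3\pi/8)$. Markov's inequality gives the result once $\eps$ is small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
There is $\lambda\in(0,c_2/2)$ such that the bound in Proposition~\ref{prop:quant} holds with $t=\lambda n$ for all large $n$. Otherwise, a diagonal choice would give a sequence $t_n=o(n)$ for which it fails infinitely often. We fix this $t$.

We first show that this tilt raises the island by a macroscopic amount. Let $\bar x$ be the limit in probability of $X/n$ under $\pi_n$, which is an average of $H$ near $x_0$. Take $v\in C_c^\infty(V)$ equal to $1$ near $\Gamma$. Its gradient is supported in the liquid region and $H$ is a minimizer, so $\mathcal I(H+\eps v)-\mathcal I(H)\le C\eps^2$. Since $\log\E_{\pi_n}e^{tY}\le t\,\E_{\pi_{n,t}}Y$ for any $Y$, the large deviation lower bound gives
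\[
\lambda n\,\E_{\pi_{n,t}}[X-n\bar x]\ge\log\E_{\pi_n}e^{t(X-n\bar x)}\ge n^2(\lambda\eps-C\eps^2-o(1)).
\]
Taking $\eps$ small, we find $\delta>0$ with $\E_{\pi_{n,t}}X\ge n(\bar x+3\delta)$ for large $n$.

As $X=O(n)$, the event $X\ge n(\bar x+2\delta)$ has $\pi_{n,t}$-probability bounded below. So there is a number $\vartheta\in\vartheta_n+\frac12+\Z$ with
\[
\vartheta\ge n(\bar x+\delta),\qquad\pi_{n,t}(\vartheta\le X<\vartheta+1)\ge\frac1{Cn}.
\]
Set
\[
A_n=\{X\ge\vartheta\},\qquad B_n=\{\vartheta\le X\le\vartheta+\tfrac18\}.
\]
The set $A_n$ is closed under raising heights. It satisfies (1) for any $c<\delta$, and so $\pi_n(A_n)\to0$. By the choice of $\lambda$, $\pi_{n,t}(B_n)\le e^{-c_2n}$. The factor $e^{tX}$ varies by at most $e^t$ on $\{\vartheta\le X<\vartheta+1\}$, so
\begin{equation}\label{eq:bottleneck}
\frac{\pi_n(B_n)}{\pi_n(A_n)}\le e^t\,\frac{\pi_{n,t}(B_n)}{\pi_{n,t}(\vartheta\le X<\vartheta+1)}\le Cn\,e^{-c_2n/2}.
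\end{equation}

If $\kappa$ is small, one step of a $\kappa$-local chain changes $X$ by less than $1/8$. The chain can then leave $A_n$ only from $B_n$. When it starts from $\pi_n(\,\cdot\mid A_n)$, its law at every time is at most $\pi_n/\pi_n(A_n)$. So \eqref{eq:bottleneck} and a union bound over time give (2) for any $c<c_2/4$.

The bound on the mixing time follows from (2) and $\pi_n(A_n)\to0$. The bound on the spectral gap follows from \eqref{eq:bottleneck}, using $\one_{A_n}$ as a test function. Finally, the Glauber dynamics can be coupled so as to preserve the order of height functions. Started from the highest cover, it therefore stays in $A_n$ for at least as long as it does from any other start.
\end{proof}

\section{Aztec diamonds and fortresses}\label{sec:aztec}

In the two-periodic weighting, the faces of one checkerboard class are labeled $a$ and $b$ alternately, and each edge takes the label of the labeled face it borders; see \cite{CY}.

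\begin{proof}[Proof of Corollary~\ref{cor:aztec}]
We check that each limit shape has an island.

For two-periodic weights with $a\ne b$, the liquid region is an annulus bounded by the two components of a curve of degree eight. The inner component is a Jordan curve with four cusps, and it encloses the gaseous region \cite{CJ,DK}; see also \cite{KO}. Let $\Gamma$ be the closure of the gaseous region, and let $V$ be bounded by a Jordan curve in the liquid region which surrounds it. The limit shape is affine on $\Gamma$. It is $C^1$ near $\overline V$ by \cite{DS}, where it is shown that the gradient can be discontinuous only at points where it approaches $\partial N$. This proves (1).

Urban renewal takes the uniform measure on the fortress to the two-periodic measure with weights $1/2$ and $1$ \cite{Pro}. It is a local operation which changes heights by a bounded amount, so the two models have the same limit shape and the same phases. We apply Theorem~\ref{thm:main} with $G$ the square-octagon lattice to obtain (2).

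For the weights of \cite{BB}, it is shown there that the liquid region is homeomorphic to the interior of the amoeba, and that each of the $(k-1)(l-1)$ holes corresponds to a gaseous region surrounded by the liquid region. We conclude as in (1).
\end{proof}

The description of the limit shape in \cite{BB} has been extended to non-generic weights in \cite{BdT}. Theorem~\ref{thm:main} applies to the islands found there in the same way.

\begin{thebibliography}{99}

\bibitem{AT} A.~Aggarwal and F.~Toninelli. Mixing times for Glauber dynamics of lozenge tilings of the hexagon. arXiv:2605.26664.

\bibitem{BB} T.~Berggren and A.~Borodin. Geometry of the doubly periodic Aztec dimer model. arXiv:2306.07482.

\bibitem{BN} T.~Berggren and M.~Nicoletti. Gaussian free field and discrete Gaussians in periodic dimer models. Preprint, 2025.

\bibitem{BR} P.~Bhakta and D.~Randall. Sampling weighted perfect matchings on the square-octagon lattice. \emph{Theoret. Comput. Sci.} 699, 2017.

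\bibitem{BdT} C.~Boutillier and B.~de Tili\`ere. Fock's dimer model on the Aztec diamond. Preprint, 2024.

\bibitem{CMT} P.~Caputo, F.~Martinelli and F.~L. Toninelli. Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. \emph{Comm. Math. Phys.} 311, 2012.

\bibitem{CDF} S.~Chhita, D.~Dauvergne and T.~Finn. The Airy line ensemble at the rough-smooth boundary. arXiv:2602.24063.

\bibitem{CJ} S.~Chhita and K.~Johansson. Domino statistics of the two-periodic Aztec diamond. \emph{Adv. Math.} 294, 2016.

\bibitem{CY} S.~Chhita and B.~Young. Coupling functions for domino tilings of Aztec diamonds. \emph{Adv. Math.} 259, 2014.

\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14, 2001.

\bibitem{CT} J.~M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.

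\bibitem{DS} D.~De Silva and O.~Savin. Minimizers of convex functionals arising in random surfaces. \emph{Duke Math. J.} 151, 2010.

\bibitem{DK} M.~Duits and A.~B.~J. Kuijlaars. The two-periodic Aztec diamond and matrix valued orthogonal polynomials. \emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem{ET} I.~Ekeland and R.~Temam. \emph{Convex Analysis and Variational Problems}. North-Holland, 1976.

\bibitem{Ken} R.~Kenyon. Local statistics of lattice dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.

\bibitem{KO} R.~Kenyon and A.~Okounkov. Limit shapes and the complex Burgers equation. \emph{Acta Math.} 199, 2007.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163, 2006.

\bibitem{Kuc} N.~Kuchumov. Limit shapes for the dimer model. arXiv:1712.08396.

\bibitem{LT15} B.~Laslier and F.~L. Toninelli. How quickly can we sample a uniform domino tiling of the $2L\times2L$ square via Glauber dynamics? \emph{Probab. Theory Related Fields} 161, 2015.

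\bibitem{LT23} B.~Laslier and F.~Toninelli. The mixing time of the lozenge tiling Glauber dynamics. \emph{Ann. H. Lebesgue} 6, 2023.

\bibitem{Lau} R.~B. Laughlin. Quantized Hall conductivity in two dimensions. \emph{Phys. Rev. B} 23, 1981.

\bibitem{LP} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. Second edition, Amer. Math. Soc., 2017.

\bibitem{LRS} M.~Luby, D.~Randall and A.~Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31, 2001.

\bibitem{Pro} J.~Propp. Generalized domino-shuffling. \emph{Theoret. Comput. Sci.} 303, 2003.

\bibitem{RT} D.~Randall and P.~Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.} 41, 2000.

\bibitem{Rum} S.~M. Rump. Ill-conditioned matrices are componentwise near to singularity. \emph{SIAM Rev.} 41, 1999.

\bibitem{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

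\bibitem{Wil} D.~B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

\end{thebibliography}

\end{document}
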